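# Riemannian Foliations and Minimal Fibrations in Non-Positive Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact manifold of negative curvature has no Riemannian foliation, and no smooth foliation by geodesics. We show that no corresponding splitting theorem holds in non-positive curvature. Every closed orientable hyperbolic 3-manifold which fibres over the circle has a real-analytic metric of non-positive sectional curvature, negative off finitely many closed geodesics, for which the fibration is a Riemannian submersion with minimal fibres. A small perturbation gives a metric of strictly negative curvature whose fibres are still minimal. The construction interpolates through a family of harmonic almost contact structures. It also yields compact non-positively curved almost Kähler manifolds which admit no Kähler metric.

*Keywords.* Riemannian foliation, geodesic vector field, minimal fibration, almost cosymplectic structure, harmonic section, pseudo-Anosov map.

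## 1. Introduction

A foliation of a Riemannian manifold is *Riemannian* if its leaves are locally equidistant. On compact manifolds of non-positive curvature such foliations appear to be very rigid. Killing fields are parallel, by Bochner's theorem, and Ranjan's integral formula [16] implies that one-dimensional Riemannian foliations are locally metric products. The general case was investigated by Walschap [20]. When the curvature is strictly negative, Zeghib [23] proved that there are no Riemannian foliations at all, and no $C^1$ foliations by geodesics. For hyperbolic 3-manifolds he also excluded continuous geodesic foliations [22], and Lytchak [14] extended the first result to singular Riemannian foliations. This leaves the *splitting problem*: is every Riemannian foliation of a compact non-positively curved manifold locally a metric product? In particular, does Zeghib's theorem survive if the curvature is non-positive, and negative on a dense open set?

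A related problem is whether a closed negatively curved 3-manifold can be fibred by minimal surfaces. Without a curvature condition, every fibration over the circle is minimal for some metric [17]. In constant curvature Anderson [2] conjectured that this never happens, and there are partial results in this direction by Hass [11], Huang and Wang [12], and Wolf and Wu [21].

To our knowledge, both the splitting problem and the variable curvature case of the second problem have remained open. We answer the first negatively and the second affirmatively, on *every* closed orientable fibred hyperbolic 3-manifold. Anderson's conjecture in constant curvature is not decided here.

Vergara-Diaz and Wood [19] regard an almost contact metric structure as a section of a homogeneous bundle, and resolve its tension and curvature into components along the characteristic field $\xi$ and the bundle $\mathcal D=\xi^\perp$. In §2 we make a similar decomposition for a foliation by equidistant minimal surfaces. The tension field of the section turns out to be the only off-diagonal term of the curvature (Proposition 2.2). The sign of the curvature can therefore be controlled by staying close to harmonic structures. In §3 we find a family of these joining the geometry *Sol* to a smooth saddle with any number $k\geq3$ of prongs. In §4 we use it to remove the singularities of the singular *Sol* metric on a mapping torus, after spreading a little of their curvature over the fibres (Theorem 4.2). In §5 we make the metric real-analytic (Theorem 5.2), and then strictly negatively curved (Theorem 5.3).

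Several ingredients are borrowed. The singular *Sol* metric is that of Cannon and Thurston [4]. Trading excess cone angle for negative curvature follows Gromov and Thurston [10]. Slowing down a pseudo-Anosov map near its singularities is the device of Gerber and Katok [8]. Passing to an analytic model while fixing a high-order jet is an idea of Gerber [7].

## 2. Almost Cosymplectic Geometry

By a *triple* $(\eta,\Omega,J)$ on a 3-manifold $M$ we mean a closed 1-form $\eta$ and a closed 2-form $\Omega$, with $\eta\wedge\Omega$ nowhere zero, together with a complex structure $J$ in $\mathcal D=\ker\eta$ such that $\Omega(Z,JZ)>0$ for $Z\neq0$. Define a vector field $\xi$ and a symmetric tensor $\gamma$ by:
$$
\eta(\xi)=1,\qquad \iota_\xi\Omega=0,\qquad \gamma(\xi,\cdot)=0,\qquad \gamma(Z,W)=\Omega(Z,JW)\quad(Z,W\in\mathcal D).
$$
For each $\varepsilon>0$ we obtain a Riemannian metric:
$$
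g_\varepsilon=\varepsilon^{-2}\eta\otimes\eta+\gamma. \tag{2-1}
$$
Then $\varepsilon\xi$ and $J$ form an almost contact metric structure whose 1-form and fundamental 2-form are closed. Such a structure is called *almost cosymplectic*.

Since $\varepsilon^{-1}\eta$ is closed and of unit length, it is locally the differential of a distance function. Hence $\mathcal D$ is tangent to a Riemannian foliation, and the orbits of $\xi$ are geodesics. Define a symmetric endomorphism $B$ of $\mathcal D$ by:
$$
2\gamma(BZ,W)=(L_\xi\gamma)(Z,W).
$$
Then $\nabla_Z\xi=BZ$, for every $\varepsilon$. Because $L_\xi\Omega=0$ the trace of $B$ vanishes, so the leaves are minimal. We denote the eigenvalues of $B$ by $\pm\lambda$.

Let $\bar\nabla$ and $\bar K$ be the Levi-Civita connection and Gauss curvature of the leaves, and let $\{F_1,F_2\}$ be an orthonormal frame of $\mathcal D$. We put:
$$
A=L_\xi B+B^2,\qquad \tau=\sum_i(\bar\nabla_{F_i}B)F_i.
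$$
None of $A,\tau,\lambda,\bar K$ depends on $\varepsilon$.

**2.1 Lemma.** *For the metric $g_1$ we have $\tau=|\nabla\xi|^2\xi-\nabla^*\nabla\xi$.*

*Proof.* We have $\nabla^2_{\xi,\xi}\xi=0$, and $\nabla^2_{Z,Z}\xi=(\bar\nabla_ZB)Z-|BZ|^2\xi$ for $Z\in\mathcal D$. Now take the trace. ∎

By [19, Theorems 3.2 and 4.3], $\tau$ is therefore the vertical tension field of the section which parametrizes the almost contact structure. The structure is harmonic precisely when $\tau=0$.

Every tangent 2-plane is spanned by a unit vector $Z\in\mathcal D$ and a non-zero vector $Y=a\xi+bJZ$. With the convention $R(U,W)=[\nabla_U,\nabla_W]-\nabla_{[U,W]}$, its sectional curvature is $Q/(\varepsilon^{-2}a^2+b^2)$, where:
$$
Q=g_\varepsilon(R(Z,Y)Y,Z).
$$

**2.2 Proposition.** *Writing $\langle\,,\rangle$ for $\gamma$, we have:*
$$
Q=-a^2\langle AZ,Z\rangle+2ab\,\langle\tau,JZ\rangle+b^2(\bar K+\varepsilon^2\lambda^2). \tag{2-2}
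$$

*Proof.* First note that:
$$
(L_\xi B)Z=[\xi,BZ]-B[\xi,Z]=(\nabla_\xi B)Z.
$$
Since $\nabla_\xi\xi=0$, it follows that:
$$
R(Z,\xi)\xi=-(\nabla_\xi B)Z-B^2Z=-AZ.
$$
Next, Codazzi's equation reads:
$$
R(Z,JZ)\xi=(\bar\nabla_ZB)JZ-(\bar\nabla_{JZ}B)Z.
$$
The derivatives of $B$ are symmetric and trace-free, so:
$$
\langle R(Z,JZ)\xi,Z\rangle=\langle(\bar\nabla_ZB)Z,JZ\rangle+\langle(\bar\nabla_{JZ}B)JZ,JZ\rangle=\langle\tau,JZ\rangle.
$$
Finally, the shape operator of a leaf is $-\varepsilon B$. By Gauss's equation the sectional curvature of $\mathcal D$ is $\bar K-\varepsilon^2\det B=\bar K+\varepsilon^2\lambda^2$. ∎

*Remark.* On a compact leaf of genus at least two, $B$ must vanish somewhere, since otherwise its eigenspaces would define a line field. At such a point $\operatorname{Ric}(\xi,\xi)=-\operatorname{Tr}A=-2\lambda^2=0$. Thus the planes of zero curvature in Theorem 4.2 cannot be avoided.

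## 3. The Local Models

Let $\Sigma$ be an oriented Riemannian surface with area form $\omega$. Let $u$ be a harmonic function on $\Sigma$, and put:
$$
X=\operatorname{grad}u,\qquad V=\tfrac12|X|^2.
$$
On $\Sigma\times\mathbb R$ we take the complex structure $J$ of $\Sigma$, and:
$$
\eta=dt,\qquad \Omega=\omega-dt\wedge *du. \tag{3-1}
$$
Since $u$ is harmonic, $\Omega$ is closed. Since $*du=\iota_X\omega$, the resulting triple has $\xi=\partial_t+X$. We emphasize that $*du$ depends only on $u$ and the conformal structure of $\Sigma$.

**3.1 Lemma.** *For the triple (3-1) we have $B=\bar\nabla X$ and $\tau=\bar KX$, and:*
$$
Q=-a^2\operatorname{Hess}V(Z,Z)+\bar K\big(a\langle X,JZ\rangle+b\big)^2+\varepsilon^2\lambda^2b^2. \tag{3-2}
$$

*Proof.* The flow of $\xi$ carries one slice to another by the flow of $X$. Hence $B=\bar\nabla X$, and:
$$
L_\xi B=L_XB=\bar\nabla_XB-[\bar\nabla X,B]=\bar\nabla_XB.
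$$
The Ricci identity on $\Sigma$ is:
$$
(\bar\nabla_ZB)W-(\bar\nabla_WB)Z=\bar R(Z,W)X.
$$
Its trace gives $\tau=\bar KX$. Differentiating $\operatorname{grad}V=BX$, and using the same identity with $W=X$, we find:
$$
\operatorname{Hess}V(Z,Z)=\langle(\bar\nabla_ZB)X+B^2Z,Z\rangle=\langle AZ,Z\rangle+\bar K\langle X,JZ\rangle^2.
$$
Now substitute in (2-2). ∎

Fix an integer $k\geq3$. On the punctured $z$-plane introduce coordinates $s\in\mathbb R$ and $\theta\in\mathbb R/k\pi\mathbb Z$ by $z=e^{2(s+i\theta)/k}$. We apply (3-1) to the following function and conformal metrics:
$$
u=\tfrac12\operatorname{Re}z^k=\tfrac12e^{2s}\cos2\theta,\qquad e^{2w(s)}(ds^2+d\theta^2). \tag{3-3}
$$
These data are invariant under multiplication of $z$ by $k$-th roots of unity. We abbreviate:
$$
m=w',\qquad \mu=e^{2s-2w}.
$$

**3.2 Lemma.** *For the data (3-3):*

(a) $\bar K=-e^{-2w}m'$ *and* $\lambda^2=(2-m)^2\mu^2$.

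(b) *The eigenvalues of* $\operatorname{Hess}V$ *are* $\mu^2\big((2-m)(4-3m)-m'\big)$ *and* $\mu^2m(2-m)$.

*Proof.* The formula for $\bar K$ is standard. For any function $F$, the $ss$, $s\theta$ and $\theta\theta$ components of the Hessian are:
$$
F_{ss}-mF_s,\qquad F_{s\theta}-mF_\theta,\qquad F_{\theta\theta}+mF_s.
$$
When $F=u$ these are $(2-m)e^{2s}$ times $\cos2\theta$, $-\sin2\theta$, $-\cos2\theta$, which gives $\lambda^2$. For (b), we have $V=\tfrac12e^{4s-2w}$, and therefore:
$$
V'=(4-2m)V,\qquad V''=\big((4-2m)^2-2m'\big)V,\qquad e^{-2w}V=\tfrac12\mu^2.
$$
The eigenvalues are $e^{-2w}(V''-mV')$ and $e^{-2w}mV'$, which simplify as stated. ∎

**3.3 Example.** If $m$ is a positive constant then $\Sigma$ is a flat cone of angle $mk\pi$. Thus $\tau=0$, and the almost contact structure is harmonic.

Suppose $w=s$, and define local coordinates $x,y$ by:
$$
e^{s+i\theta}=e^tx+ie^{-t}y. \tag{3-4}
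$$
Then $x$ and $y$ are constant along $\xi$, and:
$$
\Omega=dx\wedge dy,\qquad g_1=dt^2+e^{2t}dx^2+e^{-2t}dy^2.
$$
This is *Sol*, for which:
$$
A=1,\qquad \tau=0,\qquad \bar K=0,\qquad \lambda^2=1. \tag{3-5}
$$
On the other hand, when $m=2/k$ the cone angle is $2\pi$, and the structure extends smoothly across $z=0$.

We now let $m$ vary between these two values.

**3.4 Proposition.** *Suppose that $m\leq1$ and $0<m'\leq\frac12$ for $s\leq0$, and that $m=2/k+e^{4s/k}$ for all sufficiently negative $s$. Then the triple extends across the axis $z=0$, and is real-analytic near it. For each sufficiently small $\varepsilon$ the following hold on $\{|z|\leq1\}\times\mathbb R$.*

(a) *All sectional curvatures of $g_\varepsilon$ are at most $-c|z|^{2k-4}$, for some $c>0$.*

(b) *On the axis, the planes of zero curvature are precisely those containing $\xi$.*

*Proof.* Near the axis we have $w=2s/k+\frac k4|z|^2+\text{const}$, so the metric of $\Sigma$ is a constant multiple of:
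$$
e^{k|z|^2/2}\,|dz|^2.
$$
This is analytic, and negatively curved at $z=0$. By Lemma 3.2(a) and compactness, there is $\kappa>0$ with $\bar K\leq-\kappa$ on the closed unit disc. On this disc $|X|$ is bounded, and $\mu/|z|^{k-2}$ lies between two positive constants.

Since $2/k<m\leq1$, Lemma 3.2 gives:
$$
\operatorname{Hess}V(Z,Z)\geq\mu^2/k,\qquad \lambda^2\leq4\mu^2.
$$
Put $b'=a\langle X,JZ\rangle+b$, so that $b^2\leq2b'^2+2a^2|X|^2$. For small $\varepsilon$ it follows from (3-2) that:
$$
\begin{aligned}
Q&\leq-a^2\mu^2\Big(\frac1k-8\varepsilon^2|X|^2\Big)-b'^2\big(\kappa-8\varepsilon^2\mu^2\big)\\
&\leq-\frac{\mu^2}{2k}\,a^2-\frac\kappa2\,b'^2.
\end{aligned}
$$
For fixed $\varepsilon$, the quantity $\varepsilon^{-2}a^2+b^2$ is at most a constant multiple of $a^2+b'^2$. This proves (a).

Since $k\geq3$, each of $X$, $\lambda$ and $\operatorname{Hess}V$ vanishes at $z=0$. There (3-2) becomes $Q=\bar Kb^2$, which proves (b). ∎

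## 4. Mapping Tori

From now on $M$ is a closed orientable 3-manifold which admits a hyperbolic metric and fibres over the circle, with connected fibre $S$. Then $S$ has genus at least two and $M$ is atoroidal. By the Nielsen–Thurston classification [6], the monodromy is isotopic to a pseudo-Anosov homeomorphism $f$.

This means that $S$ has a flat metric with finitely many cone points, of angles $k\pi$ with $k\geq3$, and the following property. Away from the cone points there are isometric charts $(x,y)$, with transition maps $\pm\mathrm{id}$ plus translations, in which $df=\pm\operatorname{diag}(e^\ell,e^{-\ell})$ for some $\ell>0$. By the Gauss–Bonnet theorem there is at least one cone point.

We identify $M$ with the quotient of $S\times\mathbb R$ by $(p,t+\ell)\sim(f(p),t)$. The cone points sweep out a link $L$. On $M\setminus L$ there is a triple $(\eta,\Omega_0,J)$ with:
$$
\eta=dt,\qquad \Omega_0=dx\wedge dy,\qquad \gamma_0=e^{2t}dx^2+e^{-2t}dy^2,
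$$
and it satisfies (3-5).

Near each component of $L$, define $s,\theta$ by (3-4), with $(x,y)$ centred at the cone point, and define $z$ as in §3. Thus $e^s$ is the distance to the cone point within a fibre. After multiplying the flat metric by a constant, we may assume that the sets $\{s<4\}$ are disjoint embedded solid tori. Each is the quotient of a cylinder in $(z,t)$-space by a translation in $t$, combined with multiplication of $z$ by a $k$-th root of unity. Hence every model (3-3) descends to it, and $(\eta,\Omega_0,J)$ is the model with $w=s$.

The charts $(x,y,t)$ and $(z,t)$ make $M$ a real-analytic surface bundle. It is isomorphic to the original one, since its monodromy lies in the same mapping class. Both $\eta$ and $J$ are analytic on all of $M$. We shall alter only $\Omega_0$.

Let $M_0$ be the complement of the open tubes $\{|z|<1\}$. Its fibres are compact connected surfaces with non-empty boundary. Let $\Delta=\operatorname{div}\operatorname{grad}$ be the Laplacian of $\gamma_0$ along the fibres.

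**4.1 Lemma.** *There exist a smooth function $\psi$ and a smooth 1-form $\alpha$, both compactly supported in the interior of $M_0$, and a smooth function $\beta(s)$, such that:*

(a) *$\beta=0$ for $s\geq3$, and $\beta''>0$ for $s<3$;*

(b) *$\Delta(\psi+2\beta)>0$ on $M_0$, where $\beta$ is extended by zero outside the tubes;*

(c) *$d\alpha$ and $\psi\,\Omega_0$ have the same restriction to each fibre.*

*Proof.* On any one fibre of $M_0$, solve the Dirichlet problem for $\Delta F=1$, and extend $F$ smoothly to $M_0$. Then $\Delta F>0$ on all nearby fibres. A partition of unity on the base circle now produces a smooth function $\psi_1$ with $\Delta\psi_1>0$ throughout $M_0$.

Choose a smooth function $\chi\geq0$ which is $0$ where $s\leq1$, and $1$ outside the tubes $\{s<2\}$. By adding a function of $t$ to $\psi_1$, we arrange that $\psi=\chi\psi_1$ has integral zero over every fibre.

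Take any $\beta$ satisfying (a). Then $\Delta\beta=e^{-2s}\beta''$ is non-negative, and has a positive lower bound on $\{0\leq s\leq2\}$. Outside this region $\Delta\psi>0$. Hence (b) holds after $\beta$ is multiplied by a large constant.

For (c), trivialize $M_0$ over finitely many arcs of the circle. The fibres are connected and $\psi\,\Omega_0$ has integral zero on each. The compactly supported Poincaré lemma, with a parameter, therefore provides smoothly varying primitives supported in the interiors of the fibres. Patch these using a partition of unity on the circle, which does not affect differentiation along the fibres. Finally, extend the result to a 1-form on $M$ by requiring it to vanish on $\ker\Omega_0$. ∎

**4.2 Theorem.** *The manifold $M$ has a smooth almost cosymplectic metric $g$ with the following properties.*

(a) *The given fibration is a Riemannian submersion onto a circle, and its fibres are minimal. Their orthogonal trajectories foliate $M$ by geodesics.*

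(b) *All sectional curvatures of $g$ are non-positive.*

(c) *A plane has zero curvature if and only if it contains a tangent line of $L$, which is a finite union of closed geodesics.*

*Proof.* For small $\delta\geq0$, define a 2-form on $M_0$ by:
$$
\Omega=\Omega_0+(e^{2\delta\beta}-1)\,e^{2s}\,ds\wedge d\theta+\delta\,d\alpha. \tag{4-1}
$$
The middle term is supported in the tubes, and is closed because its coefficient depends only on $s$. Thus $(\eta,\Omega,J)$ is a triple. By Lemma 4.1(c), the metric it induces on the fibres is $G\gamma_0$, where:
$$
G=e^{2\delta\beta}+\delta\psi.
$$
Therefore:
$$
\bar K=-\frac{\Delta\log G}{2G}=-\frac\delta2\,\Delta(\psi+2\beta)+O(\delta^2).
$$
The triple depends smoothly on $\delta$, and satisfies (3-5) when $\delta=0$. Since $M_0$ is compact, there are constants $c_0,C>0$ such that, for all small $\delta$:
$$
\langle AZ,Z\rangle\geq\tfrac12,\qquad |\tau|\leq C\delta,\qquad \bar K\leq-c_0\delta,\qquad \lambda^2\leq2.
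$$
Using $2C\delta|ab|\leq\frac14a^2+4C^2\delta^2b^2$ in Proposition 2.2, we obtain:
$$
Q\leq-\tfrac14a^2-\big(c_0\delta-4C^2\delta^2-2\varepsilon^2\big)b^2\quad\text{on }M_0. \tag{4-2}
$$
Here the harmonicity of *Sol* is decisive: the tension field enters (4-2) only at second order in $\delta$, while the curvature of the fibres enters at first order.

Fix $\delta>0$ so small that these estimates hold, and:
$$
4C^2\delta<c_0,\qquad 1+\delta\beta'(0)>\tfrac23,\qquad \delta\beta''(0)<\tfrac12.
$$
Near $\partial M_0$ both $\psi$ and $\alpha$ vanish. Since $*du$ is conformally invariant, comparison of (4-1) with (3-1) shows that the triple there is the model with $w=s+\delta\beta$. For this model $m=1+\delta\beta'$. Lemma 4.1(a) implies $\beta'(0)<0$, so:
$$
2/k<m(0)<1,\qquad 0<m'(0)<\tfrac12.
$$
We can therefore extend $m$ smoothly to $s\leq0$, with $0<m'\leq\frac12$, so that $m=2/k+e^{4s/k}$ for all sufficiently negative $s$. Extend $w$ by integration. By Proposition 3.4, this extends the triple smoothly over every tube.

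Now let $g=g_\varepsilon$, with $\varepsilon$ so small that $2\varepsilon^2<c_0\delta-4C^2\delta^2$ and the conclusions of Proposition 3.4 hold in each tube. Part (a) holds for every metric of the form (2-1) with $\eta=dt$. On $L$ we have $\xi=\partial_t$, so its components are closed geodesics. Parts (b) and (c) follow from (4-2) and Proposition 3.4. ∎

A metric product has planes of zero curvature at every point, so $g$ is nowhere locally a product. This settles the splitting problem.

**4.3 Corollary.** *A closed orientable hyperbolic 3-manifold admits a non-positively curved metric with a transversely oriented Riemannian foliation of codimension one if and only if it fibres over the circle. Every closed hyperbolic 3-manifold has a finite cover with this property.*

*Proof.* The unit conormal of such a foliation is a closed nowhere zero 1-form, so the manifold fibres by Tischler's theorem [18]. The converse is Theorem 4.2. By Agol's theorem [1], every closed hyperbolic 3-manifold has a fibred finite cover. ∎

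**4.4 Corollary.** *If $b_1(M)\geq2$ then $M$ also has a metric satisfying (b) and (c) of Theorem 4.2 which carries a Riemannian foliation by dense minimal surfaces.*

*Proof.* Each class in $H^1(M;\mathbb R)$ has a representative which is a constant multiple of $dt$ on each tube $\{|z|\leq1\}$. So there is a closed form $\eta'$ of this kind, arbitrarily $C^\infty$-close to $dt$, whose group of periods is dense in $\mathbb R$. The leaves of $\ker\eta'$ are then dense.

The metric $\varepsilon^{-2}\eta'\otimes\eta'+\gamma$ arises from a triple with the same $\Omega$, so this foliation is Riemannian and minimal. On $M_0$ the curvature is negative, by continuity. In each tube the only effect is a small change of $\varepsilon$, so Proposition 3.4 still applies. ∎

Following [19, §5], we may pass to the canonical almost Hermitian structure on $M\times S^1$.

**4.5 Corollary.** *The product metric on $M\times S^1$ is almost Kähler and non-positively curved, but not Kähler. If $b_1(M)$ is even then $M\times S^1$ has no Kähler metric at all.*

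*Proof.* Let $r$ be arc length on $S^1$. Extend $J$ by sending $\varepsilon\xi$ to $\partial_r$. The Kähler form is $\Omega+\varepsilon^{-1}\eta\wedge dr$, which is closed. Since $\partial_r$ is parallel and $\xi$ is not, the structure is not Kähler. Finally, $b_1(M\times S^1)=b_1(M)+1$, whereas a compact Kähler manifold has even first Betti number. ∎

*Remarks.*

(1) Examples with $b_1(M)$ even exist. Every integral symplectic automorphism of $H_1(S)$ is induced by a pseudo-Anosov map [15], and a transvection gives $b_1(M)=b_1(S)$.

(2) Blair conjectured that a non-positively curved contact metric manifold is flat [3]; see also [13]. Theorem 4.2 shows that there is no analogous rigidity for almost cosymplectic structures. It says nothing about the contact case.

## 5. Analytic Metrics and Minimal Fibrations

We use Cartan's Theorems A and B: a coherent analytic sheaf on a real-analytic manifold is generated by its global sections, and has no higher cohomology. We also use the $C^\infty$-density of analytic functions on a compact real-analytic manifold. These facts follow from [5] and Grauert's embedding theorem [9].

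**5.1 Lemma.** *Let $\sigma$ be a smooth section of an analytic vector bundle over $M$, which is analytic near $L$. For every $q$, it is a $C^\infty$ limit of analytic sections having the same $q$-jet as $\sigma$ along $L$.*

*Proof.* Let $\mathcal E$ be the sheaf of analytic sections, and $\mathcal I$ the ideal sheaf of $L$. By Theorem B, the section of $\mathcal E/\mathcal I^{q+1}\mathcal E$ defined by $\sigma$ lifts to a global analytic section $\sigma_0$. By Theorem A and compactness, $\mathcal I^{q+1}\mathcal E$ is generated by finitely many global sections $\sigma_i$. A partition of unity gives $\sigma=\sigma_0+\sum h_i\sigma_i$ with $h_i$ smooth. Now approximate the $h_i$ by analytic functions. ∎

**5.2 Theorem.** *The metric in Theorem 4.2 may be chosen real-analytic.*

*Proof.* Write $\Omega=\Omega_1+d\alpha_1$, where $\Omega_1$ is harmonic for some analytic metric, and hence analytic. Near $L$ the form $d\alpha_1$ is analytic. Radial contraction of the $z$-discs gives it an analytic primitive there, which differs from $\alpha_1$ by a constant multiple of $dt$ plus an exact form $dh$. Cutting off $h$ and subtracting its differential, we may assume that $\alpha_1$ is analytic near $L$.

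Let $k$ now denote the largest number of prongs. Applying Lemma 5.1 to $\alpha_1$, we obtain closed analytic forms $\Omega^{(j)}\to\Omega$ with the same $2k$-jet as $\Omega$ along $L$. For large $j$, the triples $(\eta,\Omega^{(j)},J)$ define analytic metrics $g^{(j)}\to g$, with the same $2k$-jet as $g$ along $L$. These satisfy Theorem 4.2(a).

Let $d$ be the distance from $L$. By Proposition 3.4(a) and (4-2), the sectional curvatures of $g$ are at most $-c\,d^{\,2k-4}$ throughout $M$, for some $c>0$. By Taylor's theorem, the covariant curvature tensors satisfy:
$$
|R^{(j)}-R|\leq c_j\,d^{\,2k-4},\qquad c_j\to0.
$$
Hence for large $j$ the metric $g^{(j)}$ is negatively curved off $L$. On $L$ it has the same curvature as $g$. ∎

**5.3 Theorem.** *The manifold $M$ has a real-analytic metric of strictly negative sectional curvature for which every fibre is a minimal surface. Moreover, each fibre has least area in its homology class.*

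*Proof.* Let $g=\varepsilon^{-2}dt^2+\gamma$ be the metric of Theorem 5.2, with 2-form $\Omega$. By Lemma 5.1 there is an analytic function $h$ with the same 2-jet as $|z|^2$ along $L$. For small $\rho\geq0$, put:
$$
g^\rho=\varepsilon^{-2}(1+\rho h)^2dt^2+\gamma.
$$
For this metric the kernel of $\Omega$ is still orthogonal to the fibres, and $\Omega$ restricts to their area form. Thus $\Omega$ is a calibration, and the fibres minimize area in their homology class.

Let $K(\rho,P)$ be the sectional curvature of a plane $P$ with respect to $g^\rho$. Then $K(0,\cdot)\leq0$. Its zero set $\mathcal Z$ is the compact set of planes spanned by $\partial_t$ and a vector $Z\in\mathcal D$ at a point of $L$.

Along $L$ the metrics $g^\rho$ and $g$ have the same 1-jet. In the coordinates $(z,t)$ they differ only in the coefficient of $dt^2$. The coordinate formula for curvature therefore gives, at points of $L$:
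$$
g^\rho\big(R^\rho(Z,\partial_t)\partial_t,Z\big)=-\tfrac12\varepsilon^{-2}\,\partial_Z^2(1+\rho h)^2=-2\rho\,\varepsilon^{-2}|dz(Z)|^2.
$$
Hence $\partial K/\partial\rho<0$ on $\{0\}\times\mathcal Z$. By compactness, the same holds on $[0,\rho_0]\times\mathcal U$ for some $\rho_0>0$ and some open neighbourhood $\mathcal U$ of $\mathcal Z$. It follows that $K(\rho,P)<0$ for $P\in\mathcal U$ and $0<\rho\leq\rho_0$.

On the compact complement of $\mathcal U$ we have $K(0,\cdot)<0$, and this persists for small $\rho$. Therefore $g^\rho$ is negatively curved for all sufficiently small $\rho>0$. ∎
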